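\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newenvironment{proof}[1][Proof]{\noindent{\em #1:}}{\hspace*{\fill}\mbox{$\diamond$}\par\medskip}
\newcommand{\SDP}{{\sf SDP}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\val}{{\rm val}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Reaching the detection threshold by \\ stopping a semidefinite solver early}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An approximate computation often solves a regularized problem exactly.
We ask whether this regularization can make the difference between a statistically optimal method and a suboptimal one.

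We answer this question for the standard semidefinite relaxation of minimum bisection in the two-community stochastic block model, at every fixed average degree $d>1$.
One explicit point on the interior-point central path, depending only on $d$, detects the communities whenever any method can.
The exact solution of the relaxation does not.
It has a sharp threshold of its own, which is strictly above the information-theoretic threshold for every $d>1$.
The ratio of the two thresholds is $1+(1+o(1))/(8d)$ for large $d$, as predicted by Javanmard, Montanari, and Ricci-Tersenghi.
The proofs rest on a characterization of the limiting value of the relaxation by a convex program on a random tree.
\end{abstract}

\section{Introduction}

When a convex relaxation is applied to noisy data, its optimum is only a means of estimating something else.
There is then no reason in principle why solving the relaxation more accurately should give a better estimate.
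Mahoney and Orecchia~\cite{MO11} showed that three diffusions used to approximate a Laplacian eigenvector are exact solutions of regularized semidefinite programs (SDPs).
PageRank, for example, corresponds to a log-determinant regularizer.
Their wider aim was to learn when faster algorithms have better statistical properties, and they proposed studying this for intractable graph problems.

Identifying a regularizer does not show that it helps.
The strongest evidence would be a positive answer to the following question.
\begin{itemize}
\item
Can an approximate solution to the standard relaxation of an intractable problem succeed whenever success is statistically possible, while the exact solution fails?
\end{itemize}
We study this question for minimum bisection in the sparse stochastic block model.
The graph has two hidden communities and average degree $d$, and the labels of adjacent vertices have correlation $\rho$.
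An estimate correlated with the communities exists if and only if $\rho\sqrt d>1$~\cite{MNS15,Mas14,MNS18}.
The SDP relaxation is known to approach this threshold as $d\to\infty$~\cite{MS16}.
A non-rigorous cavity calculation predicts that it narrowly misses it at finite $d$~\cite{JMR16}.
Our main results are as follows.
\begin{itemize}
\item
The SDP with a log-determinant regularizer of weight $(d-1)/\sqrt d$, which is the problem solved by an interior-point method stopped early, succeeds whenever $\rho\sqrt d>1$ (Theorem~\ref{thm:stop}).
\item
The unregularized SDP has a sharp threshold $\rho_c(d)$, and $\rho_c(d)\sqrt d>1$ for every $d>1$.
Below this threshold, no solution that is computed from the graph and has vanishing relative error is correlated with the communities.
Moreover, $\rho_c(d)\sqrt d=1+(1+o(1))/(8d)$ as $d\to\inf\!ty$ (Theorem~\ref{thm:exact}).
\end{itemize}
Thus, at every degree there is an interval of signal strengths in which the solver finds the communities along the way and loses them by converging.

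The reason can be seen in a simple calculation.
A dual solution of the SDP assigns a weight $t$ to each path in the graph.
Feasibility forces the sum of $t^2$ over the roughly $d^\ell$ paths of length $\ell$ from a vertex to stay bounded.
The communities become visible when $\rho^\ell\sum t$ grows with $\ell$.
By Cauchy--Schwarz, $\sum t\lesssim d^{\ell/2}$, and equality requires equal weights on all paths.
The log-determinant produces equal weights.
The exact optimum instead adapts its weights to accidental fluctuations in the degrees, which improves the objective and weakens the signal.

\section{Overview of the model and the two procedures}

Fix $d>1$ and $0\le\rho<1$.
The $n$ vertices of $G$ receive independent uniform labels $\sigma_v=\pm1$.
Each pair $uv$ is then an edge independently with probability $d(1+\rho\sigma_u\sigma_v)/n$.
Let $A$ be the adjacency matrix, $d_v$ the degree of $v$, and $\bar A=A-\frac dn11^T$.
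We identify a function on vertices with a diagonal matrix when convenient, and ``whp'' means with probability tending to one as $n\to\infty$.
We compare two procedures.
\begin{itemize}
\item
\textbf{The exact relaxation.}
This is the bisection SDP in the form used in~\cite{MS16,FM17}:
$$
\SDP:\qquad \max\ \bar A\bullet X\qquad\mbox{s.t.}\quad X_{vv}=1\ \mbox{for all }v,\quad X\succeq0 .
$$
\item
\textbf{The stopped solver.}
Path-following methods approach the optimum of $\SDP$ by solving, for increasing values of $\eta$, the programs~\cite{VB96}
$$
\SDP_\eta:\qquad \max\ \bar A\bullet X+\tfrac1\eta\log\det X\qquad\mbox{s.t.}\quad X_{vv}=1\ \mbox{for all }v,\quad X\succeq0 .
$$
Stopping at a finite $\eta$ thus implements the log-determinant regularizer of~\cite{MO11}.
\end{itemize}

Next, we describe the local limit of $G$.
Let $T$ be a Galton--Watson tree with root $o$ and Poisson$(d)$ offspring, and write $|v|$ for the depth of $v$.
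The root has a uniform label, and each child copies its parent's label with probability $(1+\rho)/2$.
If $\phi$ is a function of the rooted labelled tree, $\phi_v$ is its value when the root is moved to $v$.
We call $\phi$ \emph{local} if it depends on a bounded number of levels.
A local function is evaluated at a vertex $v$ of $G$ by using the tree of non-backtracking walks from $v$.
We use three standard facts~\cite{BLM18,AL07,LPP95}.
\begin{itemize}
\item
\textbf{Local convergence.}
If $\phi$ is local and bounded by a polynomial in the size of a ball, then $\frac1n\sum_{v\in G}\phi_v\to\E\phi_o$ in $L^1$.
For some $c>0$, whp no ball of radius $c\log n$ contains two cycles, and only $n^{o(1)}$ balls of radius $\sqrt{\log n}$ contain a cycle.
\item
\textbf{Mass transport.}
$\E\sum_vF(o,v)=\E\sum_vF(v,o)$ for every isomorphism-invariant $F\ge0$.
In particular, no invariant rule selects a finite nonempty set of vertices when $T$ is infinite.
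\item
\textbf{The law of a path.}
$\E\sum_{|v|=\ell}F(T,o,v)=d^\ell\,\E_\ell F(T,v_0,v_\ell)$.
Under $\PP_\ell$, the unlabelled tree is a path $v_0,\dots,v_\ell$ with an independent copy of $T$, called a \emph{bush}, rooted at each $v_j$.
\end{itemize}
Let $\cH$ be the $L^2$ space of the rooted labelled tree.
It splits as $\cH_0\oplus\cH'$, where $\cH_0$ consists of the label-free functions.
An invariantly defined matrix $N$ on $T$ acts on $\cH$ by $(\cN\phi)_o=\sum_vN(o,v)\phi_v$.

Finally, we describe dual solutions on the tree.
A measurable function $\nu$ is \emph{admissible} if $0\le\nu_o\le C(1+d_o)$ for some $C$, and almost surely $\nu-A\succeq0$ on finitely supported vectors on $T$.
For $\eps>0$, put
$$
\nu^\eps_v=\nu_v+\eps(1+d_v),\qquad \Gamma=(\nu^\eps-A)^{-1},\qquad
t(u,v)=\frac{\Gamma(u,v)}{\sqrt{\Gamma(u,u)\Gamma(v,v)}} .
$$
For an edge $uv$, restrict $\nu^\eps-A$ to the component of $u$ in $T-uv$, and let $w_{uv}$ be the $(u,u)$ entry of the inverse.
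Taking Schur complements gives
\begin{equation}\label{eqn:cavity}
\nu_u^\eps=\frac1{w_{uv}}+\sum_{z\sim u,\,z\ne v}w_{zu}=\frac1{\Gamma(u,u)}+\sum_{z\sim u}w_{zu},
\qquad \frac1{\nu^\eps_u}\le w_{uv}\le\Gamma(u,u)\le\frac1\eps ,
\end{equation}
and $\Gamma(x,u)=\Gamma(x,v)w_{uv}$ when $x$ is on the side of $v$.
Hence $t\le1$ is multiplicative along paths, and $t(u,v)^2=w_{uv}w_{vu}$ on an edge.
The matrix $N_\eps=(\nu^\eps)^{-1/2}A(\nu^\eps)^{-1/2}$ has norm bounded away from one on $\ell^2(T)$.
Therefore, with constants depending on $\eps$,
\begin{equation}\label{eqn:green}
t(u,v)\asymp\sum_{j\ge0}N_\eps^j(u,v),\qquad \sum_vt(u,v)^2\le C_\eps .
\end{equation}
We will also use a converse of (\ref{eqn:cavity}).
Suppose that, on an arbitrary graph, positive numbers $w_{uv}$ satisfy
\begin{equation}\label{eqn:cert}
\nu_u\ge\frac1{w_{uv}}+\sum_{z\sim u,\,z\ne v}w_{zu}\quad\mbox{for all }v\sim u,\qquad \nu_u\ge\sum_{z\sim u}w_{zu}.
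\end{equation}
Then $\pm A\preceq\nu$ on every connected induced subgraph with at most one cycle.
To see this, orient the subgraph with out-degrees at most one, and sum $2|x_ux_v|\le x_u^2/w_{uv}+w_{uv}x_v^2$ over the arcs $u\to v$.

\section{Exact and regularized solutions of the relaxation}

\subsection{A theorem characterizing the solution to the SDP}

An \emph{assignment} gives each vertex $v$ of $T$ a vector $y_v=(\phi_v,k(v,\cdot))\in\R^j\oplus\ell^2(T;\R^j)$, for some $j$.
Here $\phi$ and $k$ are measurable and isomorphism-invariant, and $\|y_v\|$ is bounded.
A bounded function is an assignment with $k=0$.
Put $\bar y=(\E\phi_o,0)$ and
$$
\val(y)=\E\sum_{v\sim o}\ip{y_o}{y_v}-d\|\bar y\|^2,\qquad Q_\nu(y)=\E\,\nu_o\|y_o\|^2-\val(y).
$$
Let $V(\rho)$ be the supremum of $\val(y)$ over assignments of unit vectors.
Call $\nu$ \emph{feasible} if it is admissible and $Q_\nu(\phi)\ge0$ for all bounded $\phi\in\cH$.

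\begin{theorem}\label{thm:main}
The value of $\SDP$, divided by $n$, converges in probability to
$$
V(\rho)=\min\{\E\nu_o:\nu\mbox{ is feasible}\}.
$$
The minimizer $\nu$ is unique.
Along every sequence of unit assignments with $\val(y)\to V(\rho)$,
\begin{equation}\label{eqn:kkt}
\Big\|\nu_oy_o-\sum_{v\sim o}y_v+d\bar y\Big\|\to0\quad\mbox{in probability.}
\end{equation}
\end{theorem}

The difficult part is to show that the SDP gains nothing from the global structure of $G$.
For this we truncate the degrees.
Obtain $G^\Delta$ by deleting all edges at vertices of degree greater than $\Delta$, and mark each vertex with $\sigma_v$ and $\min(d_v,\Delta+1)$.
The \emph{$m$-type} of $v$ is the marked tree of non-backtracking walks of length at most $m$ from $v$ in $G^\Delta$.
There are finitely many $m$-types, each with a positive limiting frequency.
Let $\Pi_m$ be the projection that averages a vector over each $m$-type.
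Local functions of vertices or edges of the marked graph $G^\Delta$ are called \emph{$\Delta$-local}.

\begin{lemma}\label{lem:switch}
Let $N$ be a symmetric matrix supported on the edges of $G^\Delta$, with nonnegative $\Delta$-local entries.
Suppose that, for every graph, $N$ has norm at most $\theta_0$ on each connected induced subgraph of $G^\Delta$ with at most one cycle.
\begin{enumerate}
\item
For every $\theta>\theta_0$, the spectral subspace of $\cN$ for $[\theta,\infty)$ has finite dimension.
\item
Suppose $\theta_0\le1$.
For all $\delta>0$ and $m_0$ there is $m_1$ such that, with probability at least $1-\delta-o(1)$, every matrix $Y$ with $n$ rows satisfies, for some $m\in[m_0,m_1]$,
$$
\ip Y{(I-N)Y}\ge\ip{\Pi_mY}{(I-N)\Pi_mY}-\delta\|Y\|_F^2 .
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $\theta_0<\theta_1<\theta_2<\theta_3$.
Let $f$ be $0$ below $\theta_2$ and $1$ above $\theta_3$, and in between put $f(x)=(n^{(x-\theta_2)/(\theta_3-\theta_2)}-1)/(n-1)$.
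The divided difference $f_\theta(x)=(f(x)-f(\theta))/(x-\theta)$, with $f_\theta(\theta)=0$, satisfies
\begin{equation}\label{eqn:divided}
|f_\theta(x)|\le C\log n\,\big(f(x)+f(\theta)+1/n\big).
\end{equation}
Let $P$ be the spectral projection of $N$ for $|x|>\theta_1$.
If the ball of radius $L$ about $v$ has at most one cycle, then $\|N^Le_v\|\le\theta_0^L$, so
\begin{equation}\label{eqn:deloc}
\|Pe_v\|\le(\theta_0/\theta_1)^L .
\end{equation}
Put $Z=1+\|f(N)\|_F^2$.
We first show that $\|f(N)(I-\Pi_m)\|_F^2/Z$ is small in expectation when $m$ is large.

\emph{A symmetry of the model.}
Fix $R$, then a much larger $m$, and let $L=\lfloor\sqrt{\log n}\rfloor$.
Call two vertices $x_0,x_0'$ \emph{separated} if their $L$-balls in $G^\Delta$ together induce two disjoint trees.
For an $m$-type $\mathsf t$, a \emph{configuration} is a labelled graph together with isomorphisms $\iota,\iota'$ from $\mathsf t$ onto the $m$-balls of separated vertices $x_0,x_0'$.

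Choose a sign $\varsigma_v$ for each vertex $v$ at level $R$ of $\mathsf t$, and write $p=p(v)$ for its parent.
Whenever $\varsigma_v=-1$, replace the edges $\iota(p)\iota(v)$ and $\iota'(p)\iota'(v)$ by $\iota(p)\iota'(v)$ and $\iota'(p)\iota(v)$, and exchange $\iota$ and $\iota'$ on the subtree of $v$.
For each $\varsigma$, this is an involution on configurations that preserves the probability of the graph.
Tildes will denote objects of the new graph.

The matrix $B=\tilde N-N$ is supported on the switched edges.
By (\ref{eqn:deloc}), $\|PB\|_F+\|\tilde PB\|_F=o(1/\log n)$.
Expanding in the two eigenbases gives
$\|f(\tilde N)-f(N)\|_F\le C\log n\,(\|PB\|_F+\|\tilde PB\|_F)$.
Hence $\tilde Z=(1+o(1))Z$.

\emph{The effect of a switching.}
Define $Je_u=e_{\iota(u)}-e_{\iota'(u)}$, and put $a=Je_o=e_{x_0}-e_{x_0'}$.
Let $N_{\mathsf t}$ be the matrix of edge weights on $\mathsf t$, which is well defined away from the last levels.
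Let $\Sigma$ multiply the subtree of each $v$ at level $R$ by $\varsigma_v$.
For $j\le m/2$, we have $\tilde N^ja=J\Sigma N_{\mathsf t}^je_o$.
For $\theta\ge\theta_2$, put $g=\sum_{j<m/2}\theta^{-j-1}N_{\mathsf t}^je_o$.
The Neumann series and (\ref{eqn:deloc}) give, in norm and for large $n$,
$$
(\theta-N_{\mathsf t})g=e_o+O(e^{-cm}),\qquad f_\theta(\tilde N)(I-\tilde P)a=f(\theta)\big(J\Sigma g+O(e^{-cm})\big).
$$
For $\theta<\theta_2$, the left side of the second equation is zero, as is $f(\theta)$.

Now let $(\theta,x)$ be an eigenpair of $N$, let $z=J^Tx$, and let $U$ be the union of the two $R$-balls.
Since $(\tilde N-\theta)x=Bx$,
$$
\ip{f(\tilde N)a}x=f(\theta)z_o+\ip{f_\theta(\tilde N)(I-\tilde P)a}{Bx}+\ip{f_\theta(\tilde N)\tilde Pa}{\tilde PBx}.
$$
For $v$ at level $R$, put $b_v=N_{\mathsf t}(p,v)(g_pz_v-g_vz_p)$.
Direct multiplication gives $\ip{J\Sigma g}{Bx}=\sum_v(\varsigma_v-1)b_v$.
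Summing $z\,(\theta-N_{\mathsf t})g-g\,(\theta-N_{\mathsf t})z$ over levels $0,\dots,R-1$ gives $z_o=\sum_vb_v+O(e^{-cm}\|x|_U\|)$.
We bound the last inner product using (\ref{eqn:divided}), and obtain
$$
\ip{f(\tilde N)a}x=f(\theta)\sum_v\varsigma_vb_v+O\big(e^{-cm}f(\theta)\|x|_U\|\big)+O\big(\log n\,(\|f(\tilde N)a\|+1/n)\|\tilde PBx\|\big).
$$
Square this and sum over an orthonormal eigenbasis.
The last term contributes $o(\|f(\tilde N)a\|^2+n^{-2})$, and its first part can be absorbed on the left.
Then average over uniform signs $\varsigma$, which removes the cross terms between the $b_v$.

On levels $R-1$ and $R$, the entries of $g$ are bounded by the corresponding entries of $\bar g=\sum_{R-1\le j<m/2}\theta_2^{-j-1}N^j$.
Therefore
\begin{equation}\label{eqn:avg}
\E_\varsigma\|f(\tilde N)a\|^2\le C\sum_{x\in\{x_0,x_0'\}}\ \sum_{{\rm dist}(u,x)\le R}\Big(e^{-cm}+\sum_{u'\sim u}\bar g(x,u')^2\Big)\|f(N)e_u\|^2+n^{-2},
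\end{equation}
where $C$ and $c$ do not depend on $R$ or $m$.
Each $u'$ that occurs has a tree neighborhood, so $\sum_x\bar g(x,u')^2=\|\bar ge_{u'}\|^2\le Ce^{-cR}$.

\emph{Summing over pairs.}
If $n_{\mathsf t}$ vertices have type $\mathsf t$, then
$$
\|f(N)(I-\Pi_m)\|_F^2=\sum_{\mathsf t}\frac1{2n_{\mathsf t}}\sum_{x_0,x_0'\text{ of type }\mathsf t}\|f(N)(e_{x_0}-e_{x_0'})\|^2 .
$$
Whp, the pairs that are not separated contribute $o(Z)$.
Indeed, each vertex is within distance $2L+1$ of $n^{o(1)}$ others.
Also, each of the $n^{o(1)}$ vertices $v$ with a cycle in its $L$-ball has $\|f(N)e_v\|\le n^{-c}$, by (\ref{eqn:deloc}) at a radius of order $\log n$.

Whp each $n_{\mathsf t}/n$ is within a factor two of its limit, and a switching changes $n_{\mathsf t}$ by $O(1)$.
For the separated pairs, divide by $Z$, take expectations, change variables by the involution, and apply (\ref{eqn:avg}).
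The ratio below is at most one, so events of probability $o(1)$ do not matter, and we get
$$
\E\,\frac{\|f(N)(I-\Pi_m)\|_F^2}{1+\|f(N)\|_F^2}\le Ce^{-cR}+C\Delta^{R+1}e^{-cm}+o(1).
$$
The right side can be made as small as we like.
When the ratio is at most $1/2$, we have $\|f(N)\|_F^2\le1+2\,{\rm rank}\,\Pi_m$.
Thus $\|f(N)\|_F$ is tight, and so is the number of eigenvalues of $N$ above $\theta_3$.
This proves the first assertion, since local test functions for $\cN$ give test vectors for $N$.

By tightness and a second use of the estimate, $\|f(N)(I-\Pi_m)\|_F$ is arbitrarily small with probability arbitrarily close to one, once $m$ is large.
It decreases with $m$.
Taking $\theta_3=1+\delta/4$, we get $I-N\succeq-\delta/2$ on the range of $I-\Pi_m$ for all large $m$.
Finally, $N$ maps the range of $\Pi_m$ into that of $\Pi_{m+1}$.
The cross term between $\Pi_mY$ and $(I-\Pi_m)Y$ is therefore at most $C\|Y\|_F\|(\Pi_{m+1}-\Pi_m)Y\|_F$.
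The increments $(\Pi_{m+1}-\Pi_m)Y$ are orthogonal, so this is at most $\delta\|Y\|_F^2/2$ for some $m$ in any long enough interval.
\end{proof}

\begin{lemma}\label{lem:upper}
Let $\nu$ be admissible and $\delta>0$.
For all large $\Delta$ and $m_0$ there is $m_1$ such that the following holds with probability at least $1-\delta-o(1)$.
For every feasible point $X=YY^T$ of $\SDP$ there is $m\in[m_0,m_1]$ with
$$
\tfrac1n\,\bar A\bullet X\le\E\nu_o-Q_\nu(y)+\delta,
$$
where $y$ is the function of the $m$-type given by the rows of $\Pi_mY$.
\end{lemma}

\begin{proof}
Fix a small $\eps$.
Approximate $\nu^\eps$ and $w$ in probability by positive $\Delta$-local functions, keeping $\nu^\eps_u$ and $1/w_{uv}$ below $C(1+d_u)$ and $w_{uv}$ below $1/\eps$.
Raise the approximation of $\nu^\eps$ to the least value $\tilde\nu$ for which (\ref{eqn:cert}) holds on $G^\Delta$.
By (\ref{eqn:cavity}) and dominated convergence, $\E|\tilde\nu_o-\nu_o|$ can be made arbitrarily small.

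Let $A^\Delta$ be the adjacency matrix of $G^\Delta$.
Lemma~\ref{lem:switch} applies to $N=\tilde\nu^{-1/2}A^\Delta\tilde\nu^{-1/2}$, with $\theta_0=1$.
Apply it to $\tilde\nu^{1/2}Y$, noting that $\Pi_m$ commutes with $\tilde\nu$ and fixes the vector $1$.
Up to an arbitrarily small multiple of $n$, this gives
$$
\bar A\bullet X\le\Tr\,\tilde\nu-\ip{\Pi_mY}{(\tilde\nu-A^\Delta+\tfrac dn11^T)\Pi_mY}.
$$
There are finitely many types and $\|y\|\le1$, so local convergence applies uniformly in $y$.
Since $\|y\|\le1$, replacing $\tilde\nu$ and $A^\Delta$ by $\nu$ and $A$ in the limit also costs arbitrarily little.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By mass transport,
$Q_\nu(y)=Q_\nu(\phi)+\E\ip{k(\cdot,o)}{(\nu-A)k(\cdot,o)}$.
So a feasible $\nu$ has $Q_\nu\ge0$ on all assignments, and $\E\nu_o\ge V(\rho)$.
Conversely, if $Q_\nu\ge0$ on all assignments, then $\nu-A\succeq0$ on $T$.
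Otherwise, take $k(\cdot,o)$ to be the positive ground state of $\nu-A$ on a ball about $o$, on the event that its eigenvalue is negative and the ball of twice the radius has bounded size.

For a unit assignment $y$, let $\nu^y_o=\ip{y_o}{\sum_{v\sim o}y_v-d\bar y}$.
Then $|\nu_o^y|\le d_o+d$ and $\E\nu^y_o=\val(y)$.
For any assignment $z$, the unit assignment $(y\oplus\sqrt\delta z)/\sqrt{1+\delta\|z\|^2}$ has value
$\val(y)-\delta Q_{\nu^y}(z)+O(\delta^2)$, uniformly in $y$.
Hence a weak $L^2$ limit $\nu$ of $\nu^y$ along a maximizing sequence is feasible, with $\E\nu_o=V(\rho)$.

For any minimizer $\nu$ and any maximizing sequence, $Q_\nu(y)\to0$.
Let $e_o$ be the vector in (\ref{eqn:kkt}).
Cauchy--Schwarz for the form $Q_\nu$, applied to $y$ and the uniformly bounded assignment $e_v/(1+d_v)$, gives $\E\|e_o\|^2/(1+d_o)\to0$.
This proves (\ref{eqn:kkt}).
It also gives $\nu^y\to\nu$ in probability, and hence uniqueness.

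Lemma~\ref{lem:upper} bounds the value of $\SDP$ by $n(V(\rho)+o(1))$.
For the matching lower bound, approximate a unit assignment by a local one with $k$ of finite range, and evaluate it on $G$.
The kernel $k$ contributes only $O(n)$ to $1^TX1$, so local convergence gives the value $n(\val(y)+o(1))$.
\end{proof}

\noindent
Two consequences of the proof deserve mention.
First, rules of bounded radius attain the value of the SDP to any accuracy.
Second, the duality argument applies equally when all functions are required to be label-free.
We write $V_0$ and $\nu^*$ for the value and the unique minimizer of that label-free problem.
They depend only on $d$.

\subsection{The statistical consequences of stopping early and of converging}

A \emph{linear statistic} is a bounded local function $\phi_o=\sum_vk(o,v)\sigma_v$ with $k$ label-free.
On $G$, it is the vector $\sigma$ passed through a local linear filter; $\sigma$ itself is an example.

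\begin{theorem}\label{thm:stop}
Let $d>1$, $\eta=\sqrt d/(d-1)$, and $\rho>1/\sqrt d$.
There is $c>0$ such that, whp, every feasible $X$ within $cn$ of the optimum of $\SDP_\eta$ satisfies $\sigma^TX\sigma\ge cn^2$.
\end{theorem}

\begin{theorem}\label{thm:exact}
For every $d>1$ there is $\rho_c=\rho_c(d)\le1$ with the following properties.
\begin{enumerate}
\item
If $\rho<\rho_c$, then $V(\rho)=V(0)$.
Every feasible $X$ that is computed from $G$ and is within $o(n)$ of the optimum of $\SDP$ has $\phi^TX\phi/n^2\to0$ in probability, for every linear statistic $\phi$.
\item
If $\rho>\rho_c$, then $V(\rho)>V(0)$.
There are $c>0$ and finitely many linear statistics such that, whp, every feasible $X$ within $cn$ of the optimum has $\phi^TX\phi\ge cn^2$ for one of them.
\item
$\rho_c>1/\sqrt d$.
\item
$\rho_c\sqrt d=1+\frac1{8d}+o(\frac1d)$ as $d\to\infty$.
\end{enumerate}
\end{theorem}

The conclusion of Theorem~\ref{thm:stop} gives a partition directly.
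Choose a random vertex $u$, and give each $v$ an independent sign with mean $X_{uv}$.
The expected absolute correlation of these signs with $\sigma$ is at least $c$.

\paragraph{When a dual solution survives the labels.}
Both theorems use the following criterion.
For an admissible label-free $\nu$, put
$$
S_\eps(\rho)=\E\sum_v\rho^{|v|}\,t(o,v).
$$

\begin{lemma}\label{lem:crit}
$Q_\nu\ge0$ on the bounded functions in $\cH'$ if and only if $S_\eps(\rho)<\infty$ for every $\eps>0$.
\end{lemma}

\begin{proof}
The operator $\cN_\eps$ is bounded and preserves $\cH'$.
By (\ref{eqn:green}), $S_\eps(\rho)\asymp\sum_j\ip\sigma{\cN_\eps^j\sigma}$.
If $Q_\nu\ge0$ on $\cH'$, then $\cN_\eps\preceq\theta$ there for some $\theta<1$.
The spectral measure of $\sigma$ has nonnegative moments, so it is supported in $[-\theta,\theta]$, and the series converges.

Conversely, let $\phi\in\cH'$ be bounded and local, of radius $R$.
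The Markov property of the labels gives
\begin{equation}\label{eqn:cov}
\big|\E[\phi_o\phi_v\mid T]\big|\le C\rho^{\max(|v|-2R,\,0)} .
\end{equation}
If $S_\eps(\rho)<\infty$, the moments $\ip\phi{\cN_\eps^j\phi}$ are therefore bounded.
Such $\phi$ are dense, so $\|\cN_\eps\|\le1$ on $\cH'$.
Now let $\eps\to0$.
\end{proof}

\paragraph{The log-determinant and the stopped solver.}
The dual solution relevant to $\SDP_\eta$ is an affine function of the degree.
The next inequality controls its negative directions.

\begin{lemma}\label{lem:fock}
Let $|r|>1$ and $\tau=r^2-1$.
If $\E(1+d_o)y_o^2<\infty$, then
$$
\E\Big[(d_o+\tau)y_o^2-r\sum_{v\sim o}y_oy_v\Big]\ge\tau\Big(1-\frac dr\Big)(\E y_o)^2+\tau\Big(1-\frac{\rho d}r\Big)(\E\sigma_oy_o)^2 .
$$
\end{lemma}

\begin{proof}
By M\"obius inversion, a bounded function of a ball $B$ is a sum over the rooted subtrees of $B$, with coefficients $O(2^j)$ on subtrees with $j$ edges.
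Dropping the subtrees with more than $m$ edges leaves an error $O(3^{|B|}1\{|B|>m\})$, and $|B|$ has all exponential moments.
So we may assume that $y_u$ is a finite linear combination of counts of labelled subtrees rooted at $u$.
We evaluate these counts on $G$, conditionally on the labels.

Let $\pi_e$ be the probability of the pair $e$.
Expand $y_u$ in the orthonormal basis $\prod_{e\in S}(A_e-\pi_e)/\sqrt{\pi_e(1-\pi_e)}$, with coefficients $\hat y_u(S)$.
A subforest of a counted tree with $i$ edges that touches $j$ non-root vertices gives $O(n^j)$ coefficients of size $O(n^{i/2-j})$.
Here $j>i$ unless the subforest is empty or is a tree containing the root.
Thus the coefficients for which $S$ is neither empty nor a tree containing $u$ have squared sum $O(1/n)$ for each $u$.

Let $H_{uv}(x)=x_u^2+x_v^2-2rx_ux_v$.
Conditioning on the presence of each edge gives the identity
$$
\E\Big[\tau\|y\|^2+\sum_eA_eH_e(y)\Big]=\sum_S\Big[\tau\|\hat y(S)\|^2+\sum_{e\notin S}H_e\big(\sqrt{\pi_e}\,\hat y(S)+\sqrt{1-\pi_e}\,\hat y(S+e)\big)\Big].
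$$
This form is bounded, uniformly in $n$, on polynomials of bounded degree.
We may therefore set the exceptional coefficients to zero, at a cost $O(\sqrt n)$.

Note that $H_{uv}(x)\ge-\tau x_v^2$.
Consider the terms in which $S+e$ is a given tree with at least two edges.
Root that tree at a non-leaf, and let $v$ be the lower end of $e$.
Then $\hat y_v(S)=0$, since $S$ either misses $v$ or is disconnected.
So the term is at least $-\tau\hat y_v(S+e)^2$, and these terms together are paid for by $\tau\|\hat y(S+e)\|^2$.
If $S+e$ is not a tree, the term vanishes unless $S$ is a tree containing both ends of $e$; these terms total $O(1)$.

It remains to treat $S=\emptyset$.
Put $b=\hat y(\emptyset)$.
Diagonalizing $H_{uv}$ shows that the minimum of $H_{uv}(\sqrt{\pi_{uv}}\,b+x)+\tau(x_u^2+x_v^2)$ over $x$ is $-2\tau\pi_{uv}b_ub_v/r$.
The whole sum is thus at least $\tau(\|b\|^2-b^T(\E A)b/r)-O(\sqrt n)$.
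Divide by $n$ and let $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stop}]
Put $r=\sqrt d$ and $\nu_v=(d_v+d-1)/r$.
Then (\ref{eqn:cert}) holds with $w=1/r$.

\emph{The Green function.}
As $\eps\downarrow0$, the weights $w_{uv}$ of (\ref{eqn:cavity}) increase to limits that are at most $1/r$.
In the limit, $\beta=1-rw$ has the law of $s/(d+s)$, where $s$ is the sum of a Poisson$(d)$ number of independent copies of $\beta$.
Jensen's inequality gives $\E\beta\le\E\beta/(1+\E\beta)$, so $\beta=0$.
Thus $w\uparrow1/r$ and $\Gamma(o,o)\uparrow r/(d-1)=\eta$.

Under $\PP_\ell$, eliminating the bushes shows that $1/\Gamma(v_0,v_\ell)$ is the determinant of a positive definite tridiagonal matrix with off-diagonal entries $-1$.
Its diagonal entries have means at most $r+1/r+o(1)$ as $\eps\to0$.
The function $1/\det$ is convex, so $\E_\ell\Gamma(v_0,v_\ell)\ge c\,(r+o(1))^{-\ell}$.
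As $\rho d>r$, we get $S_\eps(\rho)=\infty$ for small $\eps$.
By Lemma~\ref{lem:crit}, some bounded local $\phi$ has $Q_\nu(\phi)<0$.

\emph{An upper bound.}
Let $K=\nu-\bar A+\frac dn\sigma\sigma^T$.
Lemma~\ref{lem:fock} gives $Q_\nu(y)+d(\E\sigma_oy_o)^2\ge0$ for all $y$.
By the second part of Lemma~\ref{lem:switch} and local convergence, the principal submatrix of $K$ on the vertices of degree at most $\Delta$ has least eigenvalue at least $-o(1)$ in probability.
Let $K'$ be the direct sum of this submatrix plus $\eps I$, and of $I/\eta$ on the remaining vertices.
Whp $K'\succeq\eps/2$, and then
$$
\Psi(X)=-K'\bullet X+\tfrac1\eta\log\det X
$$
is maximized over all positive definite matrices by $X^0=(\eta K')^{-1}$.

Below, $\delta$ denotes quantities that can be made arbitrarily small by taking $\eps$ small and $\Delta$ large.
The entries of $K-K'$ have absolute sum at most $\delta n$.
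So the objective $F$ of $\SDP_\eta$ satisfies, for every feasible $X$,
\begin{equation}\label{eqn:F}
\Big|F(X)-\Tr\,\nu-\Psi(X)-\tfrac dn\sigma^TX\sigma\Big|\le\delta n .
\end{equation}

\emph{A good feasible point.}
Approximate $1/x$ by polynomials on a fixed interval containing the spectrum of $K'$.
This shows that the diagonal of $X^0$, on the vertices of degree at most $\Delta$, converges locally to $1/\eta$ times the diagonal of the corresponding inverse on $T$.
That limit is at most $1$.
Being a sum over walks, it increases to $1$ as $\eps\downarrow0$ and $\Delta\uparrow\infty$.
Also $X^0_{vv}\ge1/(\eta K'_{vv})$.

For small $\alpha>0$, let $s_v=(X^0_{vv}+\alpha\phi_v^2)^{-1/2}$, so that $X^1=s(X^0+\alpha\phi\phi^T)s$ is feasible.
Since $K'X^0=I/\eta$,
$$
\Psi(sX^0s)-\Psi(X^0)=\frac1\eta\sum_v(1-s_v^2+2\log s_v)+\frac12\sum_{u,v}K'_{uv}X^0_{uv}(s_u-s_v)^2\ge-(C\alpha^2+\delta)n
$$
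whp, by dominated convergence, with $C$ independent of $\eps$ and $\Delta$.
Adding the rank-one term can only increase the determinant.
Thus (\ref{eqn:F}) gives
$$
F(X^1)\ge\Tr\,\nu+\Psi(X^0)+\big(\alpha|Q_\nu(\phi)|-C\alpha^2-\delta\big)n .
$$
Choose $\alpha$ so that $c_1=\alpha|Q_\nu(\phi)|-C\alpha^2>0$, and then make $\delta\le c_1/4$.
If $F(X)\ge F(X^1)-c_1n/4$, then (\ref{eqn:F}) and $\Psi(X)\le\Psi(X^0)$ force $\frac dn\sigma^TX\sigma\ge c_1n/4$.
\end{proof}

\noindent
One edge changes the objective by at most $2$.
The theorem therefore remains true when an adversary alters a sufficiently small linear number of edges.

\paragraph{The threshold of the exact solution.}
From now on, $\Gamma$, $w$, $t$, and $S_\eps$ refer to $\nu=\nu^*$.
Define
$$
\rho_c=\sup\{\rho\le1:\ S_\eps(\rho)<\infty\mbox{ for all }\eps>0\}.
$$

\begin{lemma}
The first two parts of Theorem~\ref{thm:exact} hold with this $\rho_c$.
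\end{lemma}

\begin{proof}
Clearly $V(\rho)\ge V_0$.
The form $Q_{\nu^*}$ splits over $\cH_0\oplus\cH'$ and is nonnegative on $\cH_0$.
If $\rho<\rho_c$ or $\rho=0$, then $\nu^*$ is feasible by Lemma~\ref{lem:crit}, so $V(\rho)=V_0$.
Conversely, if $V(\rho)=V_0$, a label-free maximizing sequence is also maximizing for $V(\rho)$.
Then (\ref{eqn:kkt}) identifies the minimizer for $V(\rho)$ with $\nu^*$, so $\rho\le\rho_c$.

\emph{Below the threshold.}
Let $\rho<\rho'<\rho_c$, let $\phi$ be a linear statistic, and put $\phi'=\phi\,1\{T\mbox{ is infinite}\}$.
We claim that
$$
a_\eps=\eps\,\E\sum_v\Gamma(o,v)\phi'_o\phi'_v\to0\qquad\mbox{as }\eps\to0 .
$$
Feasibility at $\rho'$ gives $\eps\,\E\sum_v\rho'^{|v|}\Gamma(o,v)\le1$.
By (\ref{eqn:cov}), the terms with $|v|>L$ contribute at most $C_\phi(\rho/\rho')^{L-2R}$.
For the other terms, $\eps\Gamma(o,v)\le1$, and $\eps\Gamma(o,v)\to0$ unless $\nu^*-A$ has a null vector in $\ell^2(T,1+d_v)$.
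By Perron--Frobenius, such a vector would be positive and unique up to scale.
Its maxima would form an invariant finite set, which is impossible in an infinite $T$.
This proves the claim.

Apply Lemma~\ref{lem:upper} with $\nu^*$ and $\delta\le\eps$.
For nearly optimal $X$, it gives $Q_{\nu^*}(y)\le2\eps$.
Cauchy--Schwarz for the form of $\nu^\eps-A$ on $\cH'$ then gives $\|\E\phi'_oy_o\|^2\le Ca_\eps$.
Now $\phi'$ is approximated in $L^1$ by $\phi\,1\{|T|>L\}$ for large $L$, and this in turn by a function of the $m_0$-type, for large $\Delta$ and $m_0$.
Hence $\frac1n\sum_v\phi_vY_v$, summed over the components with more than $L$ vertices, is arbitrarily small with probability arbitrarily close to one.
Given $G$, the labels of each smaller component may be flipped independently.
Those components therefore contribute $O(n^{-1/2})$ in $L^2$.

\emph{Above the threshold.}
Apply Lemma~\ref{lem:upper} with $\nu^*$ and $\delta<(V(\rho)-V_0)/4$.
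Conditionally on $T$, split $y$ into its mean, its projection $y'$ on the span of the labels, and a remainder $y''$.
The form $Q_{\nu^*}$ splits accordingly.
By the Markov property, $y'$ is again a function of the $m$-type, so its coordinates lie in a fixed finite-dimensional space of linear statistics.

Every function of one label is affine.
So the Markov property also gives $\E[\ip{y''_o}{y''_v}\mid T]=0$ for $|v|>2m$.
The moment argument of Lemma~\ref{lem:crit} then shows that $Q_{\nu^*}(y'')\ge0$.
Thus, for finitely many linear statistics $\phi^i$,
$$
\max_X\Big[\tfrac1n\bar A\bullet X-\tfrac C{n^2}\sum_i(\phi^i)^TX\phi^i\Big]\le V_0+\delta+o(1)
$$
with probability at least $1-\delta-o(1)$; we may assume $\delta<1/2$.
The left side changes by $O(1/n)$ when one edge or label is changed, because the $\phi^i$ are $\Delta$-local.
By the Efron--Stein inequality, its variance is $O(1/n)$.
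So the bound holds whp, and the second part follows.
\end{proof}

\paragraph{Why the exact solution misses the threshold.}
We now measure the loss in the Cauchy--Schwarz step of the introduction.
Fix $\eps>0$ and $d'>d$.
For a directed edge $(u,v)$, with sums over the component of $v$ in $T-uv$, put
$$
h(u,v)=\sum_xt(v,x)^2,\qquad W(u,v)=(1-d/d')\sum_xd'^{-{\rm dist}(v,x)} .
$$
Then $1\le h\le C_\eps$, $W\ge1-d/d'$, and $\E_1W=1$.
For neighbors $z\ne u$ of $v$, put
$$
p_z=\frac{t(v,z)^2h(v,z)}{h(u,v)},\qquad q_z=\frac{W(v,z)}{d'\,W(u,v)},\qquad
\kappa(u,v)=1-\sum_z\sqrt{p_zq_z}.
$$
Both $p$ and $q$ have sum at most one, so $\kappa\ge\frac12\|\sqrt p-\sqrt q\|^2$.
The \emph{forward loss} of a path is $\sum_{0<j<\ell}\kappa(v_{j-1},v_j)$.
Its \emph{backward loss} is the forward loss of the reversed path.

\begin{lemma}\label{lem:loss}
Let $\gamma>0$.
Suppose that, for all small enough $\eps$ and $d'-d$, the $\PP_\ell$-probability that both losses are less than $\gamma\ell$ is $O(e^{-2\gamma\ell})$.
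Then $\rho_c\ge\min(1,e^\gamma/\sqrt d)$.
\end{lemma}

\begin{proof}
Telescoping gives $t(v_0,v_\ell)\le Cd'^{\ell/2}W(v_0,v_1)^{1/2}\prod_{j=2}^\ell\sqrt{p_{v_j}q_{v_j}}$, with $C$ depending on $\eps$ and $d'$.
The numbers $\sqrt{p_zq_z}/(1-\kappa)$ are transition probabilities.
So the paths with forward loss at least $\gamma\ell$ contribute $O(d'^{\ell/2}e^{-\gamma\ell})$ to $\E\sum_{|v|=\ell}t(o,v)$.
By the symmetry of $t$ and mass transport, the same holds for the backward loss.
By Cauchy--Schwarz and (\ref{eqn:green}), the remaining paths contribute $O(d^{\ell/2}e^{-\gamma\ell})$.
Let $d'\downarrow d$, and note that $S_\eps$ decreases in $\eps$.
\end{proof}

\begin{lemma}
For every $d>1$, we have $\rho_c>1/\sqrt d$.
\end{lemma}

\begin{proof}
Choose a label-free maximizing sequence along which (\ref{eqn:kkt}) holds almost surely and $d\|\bar y\|$ converges, say to $\zeta$.
Then $\nu^*_v\le d_v+\zeta$.
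Suppose the neighbors of $v$ are $k$ leaves $x$ and two other vertices $u,u'$.
Eliminating the leaves from (\ref{eqn:kkt}) gives
$(\nu^*_v-\sum_x1/\nu^*_x)y_v=y_u+y_{u'}-(1+\sum_x1/\nu^*_x)d\bar y+o(1)$.
The coefficient on the left is nonnegative by admissibility, so
\begin{equation}\label{eqn:leaves}
\nu^*_v-\sum_x1/\nu^*_x\ge\frac{k\zeta}{1+\zeta}-2 .
\end{equation}

Under $\PP_\ell$, let $\xi_j=(1-d/d')\sum_xd'^{-{\rm dist}(v_j,x)}$, summed over the bush at $v_j$.
These variables are independent with mean one, and $W(v_{j-1},v_j)=\sum_{i\ge j}d'^{j-i}\xi_i$.
Call $v_j$ a \emph{fork} if it has exactly one neighbor off the path and $\xi_j\ge1/(2d)$.
As $d'\downarrow d$, $\xi_j$ tends to the mean-one martingale limit of its bush.
So the probability of a fork stays bounded below.
We choose a pattern of consecutive vertices as follows.
\begin{itemize}
\item
If $\zeta=0$, take two forks at distance $L$ with trivial bushes between them, where $1/(2L+1)>d^{-L/2}$.
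\item
If $\zeta>0$, take two forks, then a vertex whose bush consists of $k$ leaves, then two forks, where $k$ is a large constant.
\end{itemize}

\emph{The pattern occurs often.}
Cut the path into blocks.
For some $c>0$, at least $2c\ell$ interior blocks show the pattern, except with exponentially small probability.
Call $j$ \emph{spoiled} if $\xi_i>Kd^{|i-j|/2}$ for some $i$.
The number of spoiled indices is at most $\sum_iU_i$, where $U_i=1\{\xi_i>K\}(1+4\log_d(\xi_i/K))$.
Since $\E\xi_i=1$, we have $\E\,d^{U_i/8}\le1+d^{1/8}/K$.
Fix $K$ large.
Then, except with exponentially small probability, at least $c\ell$ blocks show the pattern and contain no spoiled index.
In these blocks, the values of $W$ along the path are $O(K)$ in both directions.
All these constants are uniform in $\eps$ and in $d'$ close to $d$.

\emph{Each such block causes a loss.}
We claim that the forward and backward losses at the vertices of such a block sum to at least a positive constant, when $\eps$ and $d'-d$ are small.
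By Lemma~\ref{lem:loss}, this finishes the proof.
If the claim fails, there is a sequence of such blocks along which $\eps$, $d'-d$, and the losses all tend to zero.

Let $p_j,q_j$ be the probabilities of the step from $v_j$ to $v_{j+1}$ after arriving from $v_{j-1}$.
Then $p_j-q_j\to0$.
Let $\chi_j$ be the sum of $t(v_j,x)^2$ over the bush at $v_j$.
For forks $v_i,v_j$ of the block with $i<j$,
$$
p_i\cdots p_{j-1}\frac{1-p_j}{1-p_i}=t(v_i,v_j)^2\,\frac{\chi_j}{\chi_i},\qquad
q_i\cdots q_{j-1}\frac{1-q_j}{1-q_i}=d'^{\,i-j}\,\frac{\xi_j}{\xi_i}.
$$
The numbers $q_i,\dots,q_{j-1}$, $1-q_i$, and $1-q_j$ are bounded below, so the ratio of the two expressions tends to one.
Multiplying by the same ratio for the backward direction cancels $\chi$ and $\xi$, and gives
\begin{equation}\label{eqn:rigid}
t(v_i,v_j)\to d^{-(j-i)/2}.
\end{equation}

Suppose $\zeta=0$.
Then $\nu^*\le3$ at the forks and $\nu^*\le2$ between them.
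By (\ref{eqn:cavity}), the successive weights $w$ from either fork toward the other are asymptotically at least $\frac13,\frac35,\frac57,\dots$.
So $\liminf t(v_i,v_j)\ge1/(2L+1)$, contradicting (\ref{eqn:rigid}).

Suppose $\zeta>0$, and number the five vertices $1,\dots,5$.
By (\ref{eqn:cavity}) and (\ref{eqn:rigid}),
$$
\frac1{w_{23}}\ge\frac1{\Gamma(2,2)}=w_{12}\big(t(1,2)^{-2}-1\big)\ge\frac{d-1}{3+\zeta}-o(1),
$$
and the same bound holds for $1/w_{43}$.
Thus $w_{23}$ and $w_{43}$ are bounded independently of $k$.
By (\ref{eqn:leaves}), $1/w_{32}\ge k\zeta/(1+\zeta)-2-w_{43}$.
For large $k$, this gives $\limsup t(2,4)^2\le\limsup w_{23}w_{32}<d^{-2}$, again contradicting (\ref{eqn:rigid}).
\end{proof}

\paragraph{The size of the gap.}
Finally, let $d\to\infty$.
Call a degree \emph{typical} if it is within $d^{0.6}$ of $d$, and call an edge typical if both its degrees are.
Atypical degrees have probability smaller than any power of $d$.
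We first show that the exact optimum weights each edge by essentially
$t^\circ(u,v)=((d_u-1)(d_v-1))^{-1/4}$.
Set $t^\circ=0$ on atypical edges, and extend it multiplicatively to paths.

\begin{lemma}\label{lem:weights}
Uniformly in $0<\eps\le d^{-4}$, we have
$\E_1\big[\log^2(t/t^\circ);\ \mbox{the edge is typical}\big]=O(d^{-2.6})$.
\end{lemma}

\begin{proof}
Let $\psi_v^2=(1-d^{-1.3})/((1-1/d)\sqrt{d_v-1})$ for typical $v$, and $\psi_v=0$ otherwise.
Define $s_{uv}\in[0,1)$ on edges by $s_{uv}/(1-s_{uv}^2)=\psi_u\psi_v$.
Then
\begin{equation}\label{eqn:s}
s_{uv}=\big(1-d^{-1.3}+O(d^{-1.4})\big)\,t^\circ(u,v).
\end{equation}
Let $H_z$ be the matrix on $T$ with diagonal entries $1+\sum_{u\sim v}z^2s_{uv}^2/(1-z^2s_{uv}^2)$ and edge entries $-zs_{uv}/(1-z^2s_{uv}^2)$.
We regard it also as an operator on $\cH_0$.
Our first goal is to show that $H_1+d\,\psi\psi^T\succeq0$ on $\cH_0$.

\emph{$H_1$ has at most one negative eigenvalue.}
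Let $0<z\le1$.
On an arc $u\to v$, use the inequality following (\ref{eqn:cert}) with the weight $zs_{uv}(1+\beta(1-z^2s_{uv}^2)\sqrt{d_u-1})$.
At $\beta=0$, the coefficient charged to a vertex $v$ is at most its diagonal entry, and is strictly smaller if $v$ has no outgoing arc.
If $v$ has an outgoing arc, the derivative of this coefficient in $\beta$ is $-\sqrt{d_v-1}+\sum_uz^2s_{uv}^2\sqrt{d_u-1}$, with at most $d_v-1$ terms in the sum.
This is negative by (\ref{eqn:s}).
So $H_z$ is uniformly positive definite on subgraphs with at most one cycle.
Normalizing its diagonal and applying the first part of Lemma~\ref{lem:switch}, we find that its essential spectrum on $\cH_0$ is positive.

An analytic family of Fredholm operators on a connected domain has a meromorphic inverse if it is invertible at one point~\cite{GS71}.
Since $H_0=I$, the inverse $H_z^{-1}$ is meromorphic near $[0,1]$.
For small $z$, multiplication shows that it has the kernel $z^{|v|}s(o,v)$, where $s(o,v)$ is the product along the path.

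Let $i$ have the law of $2+{\rm Poisson}(d)$.
Regard $s$ and $\psi$ as functions of degrees, and let $M$ be the operator with kernel $d\,s$ on the $L^2$ space of $i$.
By (\ref{eqn:s}), $M$ is within $O(d^{-0.9})$ of a multiple of $\psi\psi^T$.
It has one eigenvalue $\Lambda=\sqrt d\,(1+O(1/d))$, and all the others are $o(1)$.
For bounded local $\phi,\phi'$ of radius $R$, the law of a path shows that the coefficient of $z^\ell$ in $\ip\phi{H_z^{-1}\phi'}$ has the form $\ip g{M^{\ell-2R}g'}$ for $\ell>2R$.
Here $g$ and $g'$ depend linearly on $\phi$ and $\phi'$.
So the only possible pole of $H_z^{-1}$ in $[0,1]$ is a simple one at $1/\Lambda$, with a residue of rank one.
At a simple pole, the kernel of $H_z$ lies in the range of the residue.
Hence at most one eigenvalue crosses zero, and $H_1$ is invertible.

\emph{The balance term removes that eigenvalue.}
By the Schur complement formula for inertia, it suffices to show that $d\ip\psi{H_1^{-1}\psi}<-1$.
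Put $a(i)=d\psi(i)/(i-1)$.
The coefficient of $z^\ell$ in $\ip\psi{H_z^{-1}\psi}$ is $\ip a{M^\ell a}$ for $\ell\ge1$, and $\E[a^2(1-1/i)]$ for $\ell=0$.
Therefore
$$
\ip\psi{H_1^{-1}\psi}=\ip a{(I-M)^{-1}a}-\E[a^2/i].
$$
The factor $d/(i-1)$ has variance $(1+o(1))/d$.
So the component of $a$ orthogonal to the top eigenvector of $M$ has squared norm $(1+o(1))\|a\|^2/d$, which cancels $\E[a^2/i]$ to leading order.
Since $d\|a\|^2=\sqrt d\,(1+O(1/d))$, we obtain
$$
d\ip\psi{H_1^{-1}\psi}=d\|a\|^2\Big(\frac{1+O(1/d)}{1-\Lambda}+o(1/d)\Big)=-1-\frac{1+o(1)}{\sqrt d}<-1 .
$$

\emph{Comparing values.}
Put $\nu^0_v=H_1(v,v)/\psi_v^2$ on typical vertices, and $\nu^0_v=0$ elsewhere.
On the typical vertices, $H_1=\psi(\nu^0-A)\psi$.
We have thus shown that $Q_{\nu^0}\ge0$ on label-free assignments supported on typical vertices.
Hence $V_0\le\E\nu^0_o+O(d^{-10})$.

Average the first identity of (\ref{eqn:cavity}) over $v$ and use mass transport.
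With $w^\circ_{uv}=(d_u(1-1/d_v))^{-1/2}$, this gives
\begin{equation}\label{eqn:cosh}
\E\nu^\eps_o\ge\E\sum_{v\sim o}\Big[\frac1{d_ow_{ov}}+\Big(1-\frac1{d_v}\Big)w_{ov}\Big]
\ge\E\sum_{ov\text{ typical}}2\sqrt{\frac{1-1/d_v}{d_o}}\,\cosh\log\frac{w_{ov}}{w^\circ_{ov}} .
\end{equation}
On typical edges, $\nu^0$ satisfies the same identity of (\ref{eqn:cavity}), with weights $w^0_{uv}=s_{uv}\psi_u/\psi_v=w^\circ_{uv}(1+O(d^{-1.3}))$.
For $\nu^0$ and $w^0$, the two ends of (\ref{eqn:cosh}) are equal up to $O(d^{-10})$.
Since $\E\nu^\eps_o=V_0+O(d^{-3})$, subtraction shows that $\log(w/w^\circ)$ has mean square $O(d^{-2.6})$ on typical edges.
Finally, $\sqrt{w^\circ_{uv}w^\circ_{vu}}=t^\circ(u,v)(1+O(d^{-1.4}))$ on these edges.
\end{proof}

\begin{lemma}
As $d\to\infty$, we have $\rho_c\sqrt d=1+\frac1{8d}+o(\frac1d)$.
\end{lemma}

\begin{proof}
\emph{Upper bound.}
The bushes are independent, so $\E\sum_{|v|=\ell}t^\circ(o,v)\asymp\Lambda_0^\ell$.
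With $D$ a Poisson$(d)$ variable,
$$
\Lambda_0=\E\big[\sqrt D;\ D+1\mbox{ is typical}\big]=\sqrt d\,\Big(1-\frac1{8d}+O(d^{-2})\Big).
$$
Tilt $\PP_\ell$ by $t^\circ(v_0,v_\ell)$.
The tree seen from any one edge of the path then has a density with respect to $\PP_1$.
This density is a product of two independent weighted generation sizes, each normalized to have mean one.
Their second moments satisfy $m_j\le(m_{j-1}+d)/\Lambda_0^2$, where $j$ is the depth, and so they are bounded.
By Cauchy--Schwarz and Lemma~\ref{lem:weights}, the tilted mean of $\log(t/t^\circ)$ on each edge is $O(d^{-1.3})$.
Jensen's inequality now gives $\E\sum_{|v|=\ell}t(o,v)\ge c\Lambda_0^\ell e^{-O(d^{-1.3})\ell}$.
Hence $\rho_c\le e^{O(d^{-1.3})}/\Lambda_0$.

\emph{Lower bound.}
Take $\eps$ and $d'-d$ at most $d^{-4}$.
The \emph{core} of $T$ consists of the edges with two infinite sides; under $\PP_1$, an edge lies outside it with exponentially small probability.
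Let $p^\circ$ be the transition probabilities of the uniform non-backtracking walk on the core.
By mass transport, this walk preserves $\PP_1$ conditioned on the core.
The bounded function $\log h$ therefore cancels from the mean of $\log p$ along the walk.
Using Lemma~\ref{lem:weights}, and $(\nu^\eps_u\nu^\eps_v)^{-1}\le t(u,v)^2\le1$ on atypical edges, we find that the mean of $\sum_zp^\circ_z\log(p^\circ_z/p_z)$ is $O(d^{-1.3})$.
This sum is at least $\|\sqrt p-\sqrt{p^\circ}\|^2$, which is therefore $o(1/d)$ in probability.

On the other hand, the variables $W(v,z)$ at a vertex $v$ are independent with mean one, and $W(v,z)=(d_z-1)/d+O(1/d)$ in $L^2$.
By the law of large numbers, $\|\sqrt q-\sqrt{p^\circ}\|^2\ge(1-o(1))/(4d)$ in probability.
Fix $\delta>0$, and let $\mathcal B$ be the set of edges with $\kappa<(1-\delta)/(8d)$ in at least one direction.
We have shown that $\PP_1(\mathcal B)=o(1)$.

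The set $\mathcal B$ need not be local, so we use expansion to show that paths seldom visit it.
Let $N(u,v)=((d_u+d-1)(d_v+d-1))^{-1/2}$ on edges, so that $\|\cN\|\le1$ on $\cH_0$.
By Lemma~\ref{lem:fock} with $r=\pm\sqrt d$, the compression of $\cN$ to the orthogonal complement of $b_o=(d_o+d-1)^{-1/2}$ has norm at most $d^{-1/2}$.
Also $b/\|b\|\to1$ and $\cN1\to1/2$ in $L^2$.
So $\cN$ is within $o(1)$ of half the projection on constants, and $\|1_S\cN\|=o(1)$ for any event $S$ of probability $o(1)$.
Take $S$ to be the event that $o$ has more than $d\sqrt{\PP_1(\mathcal B)}$ edges in $\mathcal B$.
Outside $S$, the restriction $N_{\mathcal B}$ of $N$ to $\mathcal B$ has row sums $o(1)$.
Hence $\|\cN_{\mathcal B}\|=o(1)$.

Consider the paths of length $\ell$ from $o$ with at least $\delta\ell$ edges in $\mathcal B$.
The expected sum of $\prod_eN(e)$ over these paths is at most $2^\ell\|\cN_{\mathcal B}\|^{\delta\ell}$.
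The expected sum of $\prod_e1/N(e)$ over all paths is at most $d^\ell(3d)^{\ell+1}$.
By Cauchy--Schwarz, these paths have $\PP_\ell$-probability $O(e^{-\ell})$ when $d$ is large.
Every other long path has forward loss at least $(1-3\delta)\ell/(8d)$.
Lemma~\ref{lem:loss} completes the proof of this lemma and of Theorem~\ref{thm:exact}.
\end{proof}

\section{Discussion and Conclusion}

Our results and methods draw on work from several areas.
\begin{itemize}
\item
On implicit regularization, Leskovec, Lang, and Mahoney observed that partitions with better objective values can be worse communities~\cite{LLM10}.
Following~\cite{MO11}, Perry and Mahoney gave the log-determinant a Bayesian interpretation~\cite{PM11}, and Gleich and Mahoney identified the regularizer behind local PageRank computation~\cite{GM14}.
Wainwright and Jordan used log-determinant relaxations for approximate inference~\cite{WJ06}.
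\item
On SDPs for sparse graphs, Gu\'edon and Vershynin came within a constant factor of the threshold~\cite{GV16}, and Montanari and Sen within a factor $1+o(1)$ for large $d$~\cite{MS16}.
Javanmard, Montanari, and Ricci-Tersenghi predicted the gap and the coefficient $1/8$, with balance imposed as a constraint rather than a penalty~\cite{JMR16}.
Moitra, Perry, and Wein gave evidence for a gap by showing that monotone adversaries can shift the threshold~\cite{MPW16}.
Fan and Montanari asked how well local algorithms solve this SDP and gave nearly matching bounds on its value~\cite{FM17}; their dual certificate is the one we use for Theorem~\ref{thm:stop}.
\item
On algorithms that reach the threshold predicted in~\cite{DKMZ11}, the first results were those of~\cite{Mas14,MNS18,BLM18}, and robust versions appear in~\cite{BMR21,DdNS21,MRW24}.
The matrix $\nu-A$ in the proof of Theorem~\ref{thm:stop} is, up to scale, the Bethe Hessian of Saade, Krzakala, and Zdeborov\'a~\cite{SKZ14}.
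Its eigenvectors were analyzed by Stephan and Zhu~\cite{SZ25}, and Dong and McKenzie showed that they reach the threshold~\cite{DM26}.
What Theorem~\ref{thm:stop} adds is that the central path of the standard relaxation reaches it too.
\item
In random matrix theory, the idea of switching the edges at the boundary of a ball, used in Lemma~\ref{lem:switch}, comes from the local resampling of Bauerschmidt, Huang, and Yau~\cite{BHY19}.
The expansion in centered edge variables in Lemma~\ref{lem:fock} is familiar from the low-degree method~\cite{HS17}, and the parametrization by $\psi$ in Lemma~\ref{lem:weights} goes back to Aomoto~\cite{Aom91}.
\end{itemize}
To our knowledge, neither the existence of a sharp threshold for this SDP at fixed degree nor its strict suboptimality at every degree had been proved.

The results can be read in two ways.
From the standpoint of optimization, the log-determinant is a device for staying inside the feasible set, and its weight should be driven to zero.
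From the standpoint of statistics, it prevents the solution from fitting the random degrees, and at the weight $(d-1)/\sqrt d$ no method has a better threshold.
For $1/\sqrt d<\rho<\rho_c(d)$, solving the relaxation to vanishing error removes a correlation with the communities that the solver had already found.

Several questions remain.
We have no closed formula for $\rho_c(d)$, and we have not treated $\rho=\rho_c$.
Above $\rho_c$, we prove correlation with the labels only after a local filter, which is probably unnecessary.
It would also be useful to determine the threshold along the whole central path, and to learn whether other relaxations, such as those for coloring or for partitioning into many parts, have a statistically optimal stopping point.

\end{document}
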